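\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\allowdisplaybreaks

\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fk}{\mathfrak{k}}
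\newcommand{\su}{\mathsf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\title{Derivation of the Landau--Silin equation from the quantum many-body dynamics of a dilute Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study the time evolution of a three-dimensional gas of fermions with spin at low density. The pair interaction is repulsive and may have a hard core. Its range and its scattering length are smaller than the mean particle distance by a factor $\eps$. The gas contains of order $\eps^{-3}$ particles and is observed on the time scale where the interaction first has an effect of order one. We prove that, as $\eps\to0$, the matrix-valued phase space distribution follows the collisionless Landau--Silin equation, whose nonlinearity is an exchange field proportional to the scattering length. This holds for all times on that scale, and the initial state need not be close to a quasi-free state. The proof carries over to fermionic field operators the correction by the zero energy scattering solution that Pickl \cite{pickl} and Bo{\ss}mann and Teufel \cite{BT} use for bosons. We combine it with a Wick rule for invariant states of the free Fermi gas and with velocity averaging.
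\end{abstract}

\section{Introduction}
The system studied in this paper consists of $N$ fermions in $\R^3$ with $q$ spin states and a repulsive pair interaction. We take the mean particle distance as the unit of length and set $\hbar=2m=1$. The Hamiltonian is
\begin{equation}\label{H}
H=\sum_{j=1}^N h_j+\sum_{1\le i<j\le N}w_\eps(x_i-x_j),\qquad h:=-\Delta+U(\eps x)+\eps B(\eps x).
\end{equation}
Here $U$ is a scalar external potential and $B$ is a Zeeman field with values in the Hermitian $q\times q$ matrices. The interaction and the particle number scale as
\begin{equation}\label{scaling}
w_\eps(x)=\eps^{-2}w(x/\eps),\qquad N\ls\eps^{-3},\qquad 0<\eps\ll1,
\end{equation}
where $w\ge0$ is a fixed potential of finite range with scattering length $a$. Hard spheres are allowed. The state evolves according to
\begin{equation}\label{SE}
\ii\eps\tfrac{\mathrm d}{\mathrm dt}\Psi_t=H\Psi_t .
\end{equation}

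We observe the gas through its empirical distribution in phase space. For a matrix-valued Schwartz function $A(x,p)$, let
\begin{equation}\label{F}
\cF(A):=\eps^3\sum_{j=1}^N A^{\mathrm W}(\eps x_j,-\ii\nabla_j),\qquad
\lr{A,f}:=\frac1{(2\pi)^3}\int_{\R^6}\tr\big(A(x,p)f(x,p)\big)\dd x\dd p,
\end{equation}
where $\mathrm W$ stands for Weyl quantisation. Theorem~\ref{thm} states that if $\cF(A)$ concentrates at $\lr{A,f_0}$ in the state $\Psi_0$ for every $A$, then it concentrates at $\lr{A,f_t}$ in the state $\Psi_t$. The function $f_t$ solves the collisionless Landau--Silin equation
\begin{equation}\label{LS}
\partial_tf+2p\cdot\nabla_xf-\nabla U\cdot\nabla_pf=\cC(f):=-\ii\big[B-8\pi a\rho_f,\,f\big],\qquad
\rho_f(x):=\int_{\R^3}f(x,p)\frac{\mathrm dp}{(2\pi)^3}.
\end{equation}
For $q=2$, write $f=\frac12(\tr f+\mathbf m\cdot\boldsymbol\sigma)$ and $B=\frac12\mathbf B\cdot\boldsymbol\sigma$ with the Pauli matrices $\boldsymbol\sigma$. Then \eqref{LS} says that $\tr f$ is transported along the classical trajectories and that
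$$(\partial_t+2p\cdot\nabla_x-\nabla U\cdot\nabla_p)\,\mathbf m=(\mathbf B-8\pi a\mathbf M)\times\mathbf m,\qquad \mathbf M=(2\pi)^{-3}\textstyle\int\mathbf m\dd p.$$
Thus each spin precesses about the local magnetisation, although $w$ does not act on spin. This equation goes back to Silin \cite{silin} and, for dilute gases, to Bashkin \cite{bashkin} and to Lhuillier and Lalo\"e \cite{LL}. It is the standard model for spin waves and spin segregation in cold gases; see \cite{du} for an experiment.

Our starting point is an idea of Pickl \cite{pickl}, in the form given to it by Bo{\ss}mann and Teufel \cite{BT}. One corrects the quantity whose evolution one wants to follow by a small term built from the zero energy scattering solution. In the time derivative of the corrected quantity, a soft potential then takes the place of the singular one. Remark~\ref{rem:method} explains what is needed beyond this for a Fermi gas.

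Let us explain the scaling \eqref{scaling} before turning to earlier work. In units where the interaction is the fixed potential $w$, the density is $\varrho\sim\eps^3$. Hence $\eps\to0$ is the low density limit, and there is no small coupling constant. In the units of \eqref{H}, the kinetic energy per particle is of order one and the interaction energy per particle is of order $\eps$. The latter produces phases of order one after a time $\eps^{-1}$, which is the time scale in \eqref{SE}. It corresponds to the time $(\varrho a)^{-1}$ on which a dilute Bose gas follows the Gross--Pitaevskii equation. During this time a fermion travels a distance $\eps^{-1}$, which fixes the size of the system and gives $N\sim\eps^{-3}$. The mean free path is of order $\eps^{-2}$, so no collision term appears in \eqref{LS}.

For dilute bosons, the time-dependent Gross--Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY}. Later work includes \cite{pickl,BT} and, for three-body interactions, \cite{TV}. For dilute fermions, the equilibrium theory is well developed. Lieb, Seiringer and Solovej \cite{LSS} identified the term $8\pi a\varrho_\uparrow\varrho_\downarrow$ in the ground state energy, and Seiringer \cite{seiringer} treated positive temperatures. A Bogoliubov approach \cite{FGHP} has since led to the Huang--Yang formula \cite{GHNS}. The field $8\pi a(\tr\rho_f-\rho_f)$, whose scalar part drops out of \eqref{LS}, is the derivative of the energy found in \cite{LSS}.

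The dynamical results for fermions mostly concern mean-field regimes, where each particle interacts weakly with many others. The Vlasov equation was derived in \cite{NS,spohn}, and Hartree or Hartree--Fock equations in \cite{EESY,BPS,PP}. There are extensions to singular potentials \cite{CLS}, to extended gases at high density \cite{FPS} and to states with pairing \cite{MPS}. In these works the potential itself appears in the limit, and no scattering length. Hainzl and Schlein \cite{HS} study a low density limit, but start from the BCS equations. The derivations of the Euler equations in \cite{NY} and of the quantum Boltzmann equation in \cite{ESaY} assume ergodicity and restricted quasi-freeness of the evolved state, respectively. To our knowledge, Theorem~\ref{thm} is the first derivation of a nonlinear evolution equation from the Schr\"odinger dynamics of the repulsive dilute Fermi gas. On its time scale, it also proves a local form of restricted quasi-freeness.

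\medskip\noindent{\bf Notation.} $A\ls B$ and $A=\cO(B)$ mean $|A|\le CB$ with $C$ independent of $\eps$ and of the auxiliary parameters $\ell$ and $\kappa$ introduced later. We set $\hat u(p)=\int e^{-\ii p\cdot x}u(x)\dd x$ and $u_y=u(\cdot-y)$. On the fermionic Fock space over $L^2(\R^3;\C^q)$, the annihilation operators are $c(u)=\int\overline{u(x)}c_x\dd x$, with spin sums implied. We denote second quantisation by $\dG$ and the translation $c(u)\mapsto c(u_y)$ by $\tau_y$. Recall that $\norm{c(u)}\le\norm u_2$ and that $\norm{\dG(T)}$ is at most the trace norm of $T$. We fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and define $\eta\in\cS(\R^3)$ by $\hat\eta(\xi)=\chi(|\xi|)$.

\section{Main Result}
Let $\fe(x,p):=1+p^2+U(x)$ and let $\phi_t$ be the Hamiltonian flow of $\fe$. We work under the following assumptions.
\begin{itemize}
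\item[A1] \emph{Interaction.} The potential $w:\R^3\to[0,\infty]$ is measurable, radial and vanishes for $|x|>1$. For some $r_0\in[0,1]$, it is infinite for $|x|<r_0$ and bounded for $|x|\ge r_0$.
\item[A2] \emph{External fields.} $U$ is smooth and non-negative. $B$ is smooth, bounded and Hermitian.
\item[A3] \emph{Initial energy.} For each $\eps$, $\Psi_0$ is a normalised antisymmetric wavefunction of $N\ls\eps^{-3}$ particles with $\lr{\Psi_0,H\Psi_0}\ls\eps^{-3}$.
\item[A4] \emph{Initial profile.} There is an integrable matrix-valued function $f_0$ with $0\le f_0\le1$ and $\tr f_0\ls\fe^{-2}$ such that
$$\lim_{\eps\to0}\big\lVert\big(\cF(A)-\lr{A,f_0}\big)\Psi_0\big\rVert=0\qquad\text{for all }A\in\cS(\R^6;\C^{q\times q}).$$
\end{itemize}
For every particle number, $H$ is defined by its quadratic form. The form domain consists of the antisymmetric $H^1$ functions with finite external energy that vanish where two particles are closer than $\eps r_0$.

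The scattering length is defined by the radial solution $\varphi$ of
\begin{equation}\label{scat}
-2\Delta\varphi+w\varphi=0\quad\text{outside the hard core},\qquad \varphi(x)=1-\frac a{|x|}\quad\text{for }|x|\ge1,
\end{equation}
which is continuous and vanishes in the hard core. It is Lipschitz and satisfies $0\le\varphi\le1$; see \cite[Appendix~C]{LSSY}.

Equation \eqref{LS} is understood in its integrated form along $\phi_t$. Since $\int\fe^{-2}\dd p\ls1$, the map $\cC$ is Lipschitz on bounded sets for the norm $\sup\fe^2|f|$, so there is a unique local solution. Along each trajectory, $f$ is conjugated by unitary matrices. Hence this norm is conserved, the solution is global, and
\begin{equation}\label{fbounds}
0\le f_t\le1,\qquad \tr f_t=\tr f_0\circ\phi_{-t}\ls\fe^{-2}.
\end{equation}
Below, $f_t(x)$ also denotes the Fourier multiplier $f_t(x,\cdot)$ on $L^2(\R^3;\C^q)$.

\begin{thm}\label{thm}
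Assume A1 -- A4. Let $\Psi_t$ solve \eqref{SE} with initial datum $\Psi_0$ and let $f_t$ solve \eqref{LS} with initial datum $f_0$. Then, for every $T>0$ and $A\in\cS(\R^6;\C^{q\times q})$,
\begin{equation}\label{T1}
\lim_{\eps\to0}\ \sup_{|t|\le T}\big\lVert\big(\cF(A)-\lr{A,f_t}\big)\Psi_t\big\rVert=0 .
\end{equation}
Moreover, for $u_1,\dots,u_4\in L^2(\R^3;\C^q)$,
\begin{multline}\label{T2}
\big\langle\Psi_t,\tau_{x/\eps}\big(c^*(u_1)c^*(u_2)c(u_3)c(u_4)\big)\Psi_t\big\rangle\\
\longrightarrow\ \lr{u_4,f_t(x)u_1}\lr{u_3,f_t(x)u_2}-\lr{u_3,f_t(x)u_1}\lr{u_4,f_t(x)u_2}
\end{multline}
as $\eps\to0$, in the sense of distributions in $(t,x)\in\R^{1+3}$.
\end{thm}

\begin{remark}
\begin{enumerate}
\item By \eqref{T1}, the suitably normalised Wigner function of the $k$-particle reduced density matrix converges weakly to $f_t^{\otimes k}$. Mixed states are covered as well, since the proof is unchanged if $\Psi_0$ takes values in an auxiliary Hilbert space.
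\item If $f_0$ is projection-valued, as for a spin-textured Fermi sea, it suffices in A4 that the expectation of $\cF(A)$ converges to $\lr{A,f_0}$. Indeed, $f_0$ is then an extreme point of the set $\cX$ in Definition~\ref{def:X}, so the measure in Lemma~\ref{lem:classical} is a point mass.
\item In a Slater determinant the variance of $\cF(A)$ is $\cO(\eps^3)$. For bounded $w$, A3 and A4 therefore hold for Slater determinants with bounded density, $\cO(\eps^{-3})$ particles and one-body energy $\cO(\eps^{-3})$, provided their Wigner functions converge weakly to an $f_0$ as in A4. No short-range correlations have to be prepared. For hard spheres one can use products of Slater determinants in separated cubes of fixed size, each multiplied by $\prod_{i<j}\varphi((x_i-x_j)/\eps)$ and normalised. One then lets the size of the cubes grow slowly as $\eps\to0$.
\item The proof uses compactness and gives no rate of convergence. It does not reach the longer time scale of the quantum Boltzmann equation.
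\end{enumerate}
\end{remark}

\section{Proof of the main theorem}
We call a family $\Psi=\Psi^\eps$ of wavefunctions of $N\ls\eps^{-3}$ particles a \emph{family of bounded energy} if $\lr{\Psi,\cE\Psi}\ls1$, where $\cE:=\eps^3H+2$. For small $\eps$ we have $\cE\ge1$, and $\cE$ dominates $\eps^3$ times the kinetic energy. We will show that \eqref{LS} holds on average for \emph{every} family of bounded energy. Polarisation turns this into an estimate of the fluctuations, to which Gr\"onwall's inequality applies.

To say what ``on average'' means, we describe limits of states by measures, in the spirit of Ammari and Nier \cite{AN}. A second scale will be needed later, so we keep the semiclassical parameter general.

\begin{definition}\label{def:X}
Let $\cX$ be the set of measurable Hermitian matrix-valued functions $n$ on $\R^6$ with $0\le n\le1$. It is compact and metrisable in the weak-$*$ topology of $L^\infty$. For $0<\kappa\le1$ and $A\in\cS$, let
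$$\cF^\kappa(A):=\kappa^3\dG\big(A^{\mathrm W}(\kappa x,-\ii\nabla)\big),\qquad\text{so that }\cF=\cF^\eps.$$
A \emph{polynomial} $P$ on $\cX$ is a polynomial in finitely many functions $n\mapsto\lr{A,n}$. The operator $P(\cF^\kappa)$ is obtained by substituting $\cF^\kappa(A)$ for $\lr{A,n}$, in any order.
\end{definition}

\begin{lem}\label{lem:classical}
Let $\kappa\to0$ along a sequence and let $\Psi^\kappa$ be bounded in Fock space. There are a subsequence and a finite positive measure $\mu$ on $\cX$ such that
$\lr{\Psi^\kappa,P(\cF^\kappa)\Psi^\kappa}\to\int P\dd\mu$ for all polynomials $P$. In particular,
\begin{equation}\label{normP}
\limsup_{\kappa\to0}\norm{P(\cF^\kappa)}\le\sup_\cX|P| .
\end{equation}
If $\Psi^\kappa$ has at most $M\kappa^{-3}$ particles, then $\int\tr\rho_n\dd x\le M$ for $\mu$-almost every $n$.
\end{lem}

Differentiating the expectation of $\cF(A)$ directly would produce the commutator with $w_\eps$. This is meaningless for hard spheres. For bounded $w$, factorising it would give the wrong constant $\int w$ in place of $8\pi a$. We therefore build the scattering solution into the field operators.

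\begin{definition}\label{def:phi}
For $2\eps<\ell\le1$, let
$$\varphi_\ell(x):=1-\big(1-\varphi(x/\eps)\big)\chi(|x|/\ell),\qquad
v_\ell(x):=2a\,\one_{|x|\ge\ell/2}\,\Delta\frac{\chi(|x|/\ell)}{|x|}.$$
\end{definition}

The soft potential $v_\ell=\ell^{-3}v_1(\cdot/\ell)$ is smooth, compactly supported and independent of $\eps$. Its integral is $8\pi a$.

\begin{definition}\label{def:b}
Fix $R\ge1$ and a smooth function $0\le\zeta\le1$ that equals one for $|x|\le R+1$ and vanishes for $|x|\ge R+2$. Let $y\in\R^3$ and let $u$ be smooth and supported in $|x-y|\le R$. For a configuration $X=(x_1,x_2,\dots)$, let $V_k$ be the Voronoi cell of $x_k$ and set
$$F(x;X):=\varphi_\ell(x-x_k)\ \text{ for }x\in V_k,\qquad
\nu(X):=\sum_k\zeta(x_k-y),\qquad
\Theta:=\chi(\nu/\nu_*),\quad \nu_*:=\eps^{-4/5}.$$
The \emph{corrected annihilation operator} and the \emph{soft interaction term} are
$$(b(u)\Psi)(X):=\Theta(X)\int\overline{u(x)}F(x;X)(c_x\Psi)(X)\dd x,\qquad
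J_\ell(u):=\int c_z^*c_z\,c\big(v_\ell(\cdot-z)u\big)\dd z .$$
The \emph{local energy norm} at $y$ is given by
$$\norm\Psi_y^2:=\norm\Psi^2+\int_{|z-y|\le R+4}\big(\norm{c_z\Psi}^2+\norm{\nabla c_z\Psi}^2\big)\dd z .$$
We write $\cO_y(\lambda)$ for a sesquilinear form bounded by $C\lambda\norm\Phi_y\norm\Psi_y$.
\end{definition}

The factor $F$ correlates the annihilated particle with its nearest neighbour, and $\Theta$ removes extremely dense configurations. For every compact set $K\subset\R^3$ and every $\Psi$ with $N\ls\eps^{-3}$ particles,
\begin{equation}\label{localsum}
\int_K\norm\Psi_{x/\eps}^2\dd x\ls\lr{\Psi,\cE\Psi}.
\end{equation}
The first proposition says that $b(u)$ evolves as if the interaction were $\eps v_\ell$.

\begin{prop}\label{prop:soft}
Let $0<\ell\le1$ and let $\eps$ be sufficiently small, depending on $\ell$. With constants depending only on $w$, $q$, $R$ and $\norm u_{C^2}$, the following holds.
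\begin{enumerate}
\item The operators $b(u)$ and $b(u)^*$ are continuous on the form domain of $H$. They, as well as $c(u)$ and $c^*(u)$, are uniformly bounded with respect to $\norm\cdot$ and $\norm\cdot_{y'}$ for all $y'\in\R^3$.
\item $b(u)=c(u)+\cO_y(\eps\sqrt\ell)$.
\item $|\lr{\Phi,J_\ell(u)\Psi}|\ls\ell^{-1/2}\norm{\nu^{1/2}\Phi}\norm\Psi_y$.
\item On the form domain, $[b(u),H]=b(hu)+\eps J_\ell(u)+\cO_y(\eps\sqrt\ell)$.
\end{enumerate}
\end{prop}

One consequence is compactness in time. If there is a hard core, we extend $G_K:=\chi(\cE/K)$ by zero to the wavefunctions supported inside the cores.

\begin{prop}\label{prop:compact}
\begin{enumerate}
\item For $A\in\cS$ and $K\ge1$, $\norm{[G_K,\cF(A)]}\to0$ on the $N$-particle space as $\eps\to0$.
\item Let $\Psi_t$ be the evolution of a family of bounded energy. Every sequence $\eps\to0$ has a subsequence along which
$\lr{\Psi_t,P(\cF)\Psi_t}\to\int P\dd\mu_t$
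for all polynomials $P$, locally uniformly in $t$. Here $\mu_t$ is a weakly continuous family of measures on $\cX$.
\end{enumerate}
\end{prop}

The term $J_\ell$ brings in the local four-point function. The next proposition expresses it through the macroscopic distribution, with no hypothesis on the state other than the energy bound.

\begin{prop}\label{prop:wick}
Along a subsequence as in Proposition~\ref{prop:compact}, the left side of \eqref{T2} converges in the sense of distributions to
$$\int_\cX\Big(\lr{u_4,n(x)u_1}\lr{u_3,n(x)u_2}-\lr{u_3,n(x)u_1}\lr{u_4,n(x)u_2}\Big)\dd\mu_t(n).$$
\end{prop}

Together, Propositions~\ref{prop:soft} and~\ref{prop:wick} give the averaged equation.

\begin{prop}\label{prop:eq}
Let $\mu_t$ be as in Proposition~\ref{prop:compact}. Let $t>0$, $A\in C_c^\infty(\R^6;\C^{q\times q})$ and $A_s:=A\circ\phi_{t-s}$. Then
\begin{equation}\label{avLS}
\int\lr{A,n}\dd\mu_t=\int\lr{A_0,n}\dd\mu_0+\int_0^t\!\int\lr{A_s,\cC(n)}\dd\mu_s\dd s .
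\end{equation}
\end{prop}

The function $n\mapsto\lr{A_s,\cC(n)}$ is Borel, being a pointwise limit of polynomials. It is bounded on the support of $\mu_s$ by the last statement of Lemma~\ref{lem:classical}.

\begin{remark}\label{rem:method}
In \cite{pickl,BT} the correction is attached to a functional that counts the particles outside the condensate, and the errors are estimated with the projection onto the condensate. Here there is no condensate, and the energy lies far above that of the ground state. We attach the correction to each field operator and estimate the errors by the local kinetic energy alone. The nearest neighbour form of $F$ is due to Dyson \cite{dyson}. The inequality of Lieb and Yau \cite{LY} serves a purpose similar to the one it has in \cite{LSS}. Inserting $F$ is also analogous to the use of oscillating test functions in homogenisation \cite{CM}.

In \cite{BT}, the problem with the soft potential is covered by an earlier theorem. Here it has to be solved as well, because $v_\ell$ is not a mean-field interaction. The division of Proposition~\ref{prop:wick} into a microscopic and an intermediate step follows the one-block and two-blocks scheme of \cite{GPV}. For the first step, compare the studies \cite{LR,HKK} of the long-time behaviour of the free Fermi gas. The second step adapts G\'erard's proof \cite{gerard} of velocity averaging \cite{GLPS}.
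\end{remark}

\noindent\emph{Proof of Theorem~\ref{thm}.}
Take a subsequence and probability measures $\mu_t$ as in Proposition~\ref{prop:compact}. By A4, $\mu_0=\delta_{f_0}$. We show that $\mu_t=\delta_{f_t}$. As the subsequence was extracted from an arbitrary sequence, \eqref{T1} and \eqref{T2} then follow from Propositions~\ref{prop:compact} and~\ref{prop:wick}. We consider $t>0$; negative times are treated in the same way.

Fix $t$ and $A\in C_c^\infty$, and set
$$\Xi:=\big(\cF(A)-\lr{A,f_t}\big)\Psi_t,\qquad m:=\lim\norm\Xi=\norm{\lr{A,n-f_t}}_{L^2(\mu_t)}.$$
Let $\Psi_s'$ be the solution of \eqref{SE} with $\Psi_t'=G_K\Xi$. This is a family of bounded energy. Since $\norm{(1-G_K)\Psi_t}\ls K^{-1/2}$, Proposition~\ref{prop:compact}a gives $\limsup\norm{\Psi'_t-\Xi}\ls K^{-1/2}$.

Apply Propositions~\ref{prop:compact} and~\ref{prop:eq} to the four families $\Psi_s+\ii^k\Psi_s'$, passing to a further subsequence. By polarisation, we obtain complex measures $\mu_s'$ which satisfy \eqref{avLS} and
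$$\int P\dd\mu_s'=\lim\lr{\Psi_s',P(\cF)\Psi_s}.$$
Their total mass does not depend on $s$. Moreover $|\int P\dd\mu_s'|\le m\norm P_{L^2(\mu_s)}$, so $\mu_s'$ has a density with respect to $\mu_s$ whose $L^2$ norm is at most $m$. Subtract from \eqref{avLS} the same identity for $f_s$, multiplied by the total mass. The term at time zero vanishes, and the left side becomes $\lim\lr{\Psi_t',\Xi}=m^2+\cO(K^{-1/2})$. Letting $K\to\infty$, we arrive at
\begin{equation}\label{fluct}
\norm{\lr{A,n-f_t}}_{L^2(\mu_t)}\le\int_0^t\big\lVert\lr{A_s,\cC(n)-\cC(f_s)}\big\rVert_{L^2(\mu_s)}\dd s .
\end{equation}

If $A$ is a multiple of the identity matrix, the right side is zero. Thus, for every $s$, we have $\tr n=\tr f_s$ for $\mu_s$-almost every $n$. By \eqref{fbounds}, such $n$ satisfy $|n|\ls\fe^{-2}$ and $\norm{\rho_n}_\infty\ls1$, and $\norm{\fe n}_2$ is uniformly bounded. We also have
$$\norm{\rho_n-\rho_{f_s}}_2\ls\norm{\fe(n-f_s)}_2,\qquad \sup_x\int\fe^2|f_s|^2\dd p\ls1 .$$
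Writing $[\rho_n,n]-[\rho_{f_s},f_s]=[\rho_n,n-f_s]+[\rho_n-\rho_{f_s},f_s]$, we conclude that
$$\norm{\fe(\cC(n)-\cC(f_s))}_2\ls\norm{\fe(n-f_s)}_2 .$$
Choose $A^{(1)},A^{(2)},\ldots\in C_c^\infty$ such that the functions $A^{(j)}/\fe$ form an orthonormal basis of $L^2(\R^6;\C^{q\times q})$. The flow preserves $\fe$ and Lebesgue measure, so the $A_s^{(j)}/\fe$ form such a basis too. Take the $\ell^2$ norm of \eqref{fluct} with respect to $j$. By Minkowski's inequality, the bounded function
$$\alpha(t):=\Big(\int\norm{\fe(n-f_t)}_2^2\dd\mu_t\Big)^{1/2}$$
satisfies $\alpha(t)\ls\int_0^t\alpha(s)\dd s$. Hence $\alpha=0$.\qed

\section{Proofs of the propositions}
\subsection{Preliminaries}
We use three standard facts of semiclassical analysis; see e.g.\ \cite{zworski}. For $A\in\cS$, the operator $A^{\mathrm W}(\kappa x,-\ii\nabla)$ has norm $\cO(1)$. Its trace norm is $\cO(\kappa^{-3})$. It differs from the anti-Wick quantisation of $A$ by $\cO(\kappa^{-2})$ in trace norm. All constants are Schwartz seminorms of $A$.

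\begin{proof}[Proof of Lemma~\ref{lem:classical}]
By these facts, $\norm{\cF^\kappa(A)}$ is bounded by a seminorm of $A$, and $[\cF^\kappa(A),\cF^\kappa(A')]=\cO(\kappa^3)$. Positivity of the anti-Wick quantisation gives
$$-\cO(\kappa)\le\cF^\kappa(A)\le\lr{A,1}+\cO(\kappa)\qquad\text{for }A\ge0 .$$
As $\cS$ is separable, there is a subsequence along which the expectations of all $P(\cF^\kappa)$ converge. The limit is a positive functional on a commutative algebra. In its GNS representation, the generators are bounded operators which depend continuously on $A$ and lie between $0$ and $\lr{A,1}$ for $A\ge0$. Every character of the $C^*$-algebra they generate is therefore given by an element of $\cX$. The Riesz--Markov theorem yields $\mu$.

For \eqref{normP}, apply this to $|P|^2$ and almost maximising unit vectors. The last statement follows from $\cF^\kappa(A)\le M\norm A_\infty+\cO(\kappa)$, valid on states with at most $M\kappa^{-3}$ particles.
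\end{proof}

Let $\fq$ be the linear span of the operators $c^*(u)c(u')$ with $u,u'\in C_c^\infty(\R^3;\C^q)$. For $Q=\dG(T)\in\fq$, we define
$$\dot Q:=\dG(\ii[-\Delta,T]),\qquad P_mQ:=\dG\big(\tfrac12\{-\ii\partial_m,T\}\big),$$
and we let the symbol $\sigma_Q(p)$ be the diagonal of the kernel of $T$ in momentum space. Thus $\sigma_Q=\hat u\,\hat u'^{\,*}$ for $Q=c^*(u)c(u')$, and $\sigma_{P_mQ}=p_m\sigma_Q$. The symbols are dense in $\cS(\R^3;\C^{q\times q})$, because convolutions of test functions span a dense subspace.

\begin{lem}\label{lem:calc}
Let $Q\in\fq$, $\theta\in\cS(\R^3)$ and $A=\theta\otimes\sigma_Q$. With errors in operator norm,
\begin{enumerate}
\item $\int\theta(x)\tau_{x/\kappa}Q\dd x=\cF^\kappa(A)+\cO(\kappa)$;
\item $\tau_y\dot Q=-2\sum_m\partial_{y_m}\tau_y(P_mQ)$;
\item $\ii[\dG(h),\tau_yQ]=\tau_y\dot Q+\cO(\eps)$, uniformly for $\eps y$ in a compact set;
\item for compactly supported $\theta$,
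$$\frac\ii\eps\int\theta(x)[\dG(h),\tau_{x/\eps}Q]\dd x=\cF\big(2p\cdot\nabla_xA-\nabla U\cdot\nabla_pA+\ii[B,A]\big)+\cO(\eps).$$
\end{enumerate}
\end{lem}
\begin{proof}
If $W$ is the Weyl symbol of $T$, the left side of (a) equals $\cF^\kappa(A')$ with $A'(x,p)=\int\theta(x-\kappa z)W(z,p)\dd z$. Since $A'=A+\cO(\kappa)$ in $\cS$, (a) follows. Part (b) is the product rule. For (c) and (d), expand $U$ and $B$ around $\eps y$. The constant $U(\eps y)$ drops out of the commutator, and $\dG(\ii[x_m,T])$ has the symbol $-\partial_{p_m}\sigma_Q$. The kinetic term in (d) is obtained from (b), an integration by parts and (a).
\end{proof}

Let $\delta_k$ denote the distance from $x_k$ to the nearest other particle, of any spin. Lieb and Yau \cite[Theorem~5]{LY} proved that, for antisymmetric wavefunctions of any number of particles with $q$ spin states,
\begin{equation}\label{LY}
\sum_k\norm{\delta_k^{-1}\Psi}^2\le C_q\sum_k\norm{\nabla_k\Psi}^2 .
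\end{equation}

\begin{lem}\label{lem:LY}
In the notation of Definition~\ref{def:b},
$$\Big\langle\Psi,\Big(\nu^{5/3}+\sum_k\one_{|x_k-y|\le R+2}\,(1+\delta_k^{-2})\Big)\Psi\Big\rangle\ls\norm\Psi_y^2 .$$
\end{lem}
\begin{proof}
Choose smooth functions with $g^2+g'^2=1$, where $g=1$ for $|x-y|\le R+3$ and $g=0$ for $|x-y|\ge R+4$. For each set $I$ of indices, apply \eqref{LY} in the variables $x_k$, $k\in I$, to $\prod_{k\in I}g(x_k)\prod_{k\notin I}g'(x_k)\Psi$. Summed over $I$, the right sides give $C_q\sum_k\norm{\nabla_k(g(x_k)\Psi)}^2\ls\norm\Psi_y^2$. If $|x_k-y|\le R+2$ and $\delta_k\le1$, only sets $I$ containing both $k$ and its nearest neighbour contribute. This bounds the sum over $k$.

Next, let $\delta_k':=\min(\delta_k,1)$ and sum over the particles with $|x_k-y|\le R+2$. The balls of radius $\delta_k'/2$ around them are disjoint, so $\sum\delta_k'^3\ls1$. By H\"older's inequality, $\nu^{5/3}\ls\sum\delta_k'^{-2}$.
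\end{proof}

\subsection{Microscopic structure}
Let $m(x):=\eps|x|^{-1}\one_{|x|\le\ell}$. The following properties are read off from \eqref{scat} and Definition~\ref{def:phi}:
\begin{equation}\label{mbounds}
|1-\varphi_\ell|\ls m,\quad |\nabla\varphi_\ell|\ls\frac m{|x|},\quad \eps|v_\ell|\ls\frac m{\ell|x|},\quad
\norm m_2\ls\eps\sqrt\ell,\quad\norm{\nabla\varphi_\ell}_2\ls\sqrt\eps .
\end{equation}
Furthermore, $\varphi_\ell$ solves the scattering equation for $w_\eps$ in $|x|<\ell/2$ and equals $1-\eps a\chi(|x|/\ell)/|x|$ for $|x|\ge\eps$. Hence
\begin{equation}\label{weakscat}
\int\big(2\nabla\varphi_\ell\cdot\nabla g+w_\eps\varphi_\ell\,g\big)\dd x=\eps\int v_\ell\,g\dd x
\end{equation}
for every $g\in W^{1,1}(\R^3)$ that vanishes in the hard core. Inside the core, we set $w_\eps\varphi_\ell=0$.

For a kernel $\su(x;X)$ that is symmetric in $X$, define
$$(c[\su]\Psi)(X):=\int\overline{\su(x;X)}\,(c_x\Psi)(X)\dd x,\qquad \su^z(x;X):=\su(x;X,z).$$
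Thus $b(u)=c[\Theta uF]$. We use the superscript $z$ in the same way for functions of $X$ alone.

\begin{lem}\label{lem:bounded}
Let $\vartheta$ be a function of $\nu$ with $|\vartheta|\le1$ that vanishes for $\nu>\nu_*$, and let $\su=\vartheta uF$. Then, uniformly in $z$,
\begin{enumerate}
\item $\norm{c[\su]-\vartheta c(u)}+\norm{c[\su^z]-\vartheta^zc(u)}\ls\eps^{1/5}$;
\item for $\vartheta=\Theta$, $\norm{c[\nabla_z\su^z]}\ls1$ and $\sup_X\norm{\su(\cdot;X)}_{H^1}\ls1$;
\item $\norm{\nu^{1/2}(b(u)-c(u))\Psi}\ls\eps^{1/5}\norm\Psi_y$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a kernel $\su'$ vanishes unless $|x-y|\le R$ and $\nu(X)\le\nu_*$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{crude}
\norm{c[\su']}\le(\nu_*+1)^{1/2}\sup_X\norm{\su'(\cdot;X)}_2 .
\end{equation}
For $|x-y|\le R$, at most $\nu(X)$ particles contribute to $1-F$ and $\nabla F$. By \eqref{mbounds},
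\begin{equation}\label{Fbounds}
\norm{u(1-F)}_2^2\ls\eps^2\ell\,\nu,\qquad\norm{u\nabla_xF}_2^2\ls\eps\nu,\qquad\norm{u\nabla_zF^z}_2^2\ls\eps .
\end{equation}
Since $\eps\nu_*=\eps^{1/5}$, part (a) follows from \eqref{crude}. In (b), the term with $\nabla_z\Theta^z$ is bounded by (a), and the remaining terms by \eqref{crude} and \eqref{Fbounds}.

For (c), note that $c(u)$ and $b(u)$ lower $\nu$ by exactly one. We use (a) for $b(u)-\Theta c(u)$. For $(1-\Theta)c(u)$, we use $\nu\one_{\nu\ge\nu_*/2}\ls\nu_*^{-2/3}\nu^{5/3}$ and Lemma~\ref{lem:LY}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:soft}}
\subsubsection{Proof of (a), (b) and (c)}
With $\su=\Theta uF$, the anticommutation relations give
$$c_z\,b(u)=-c[\su^z]c_z,\qquad c_z\,b(u)^*=\su(z;\cdot)-c[\su^z]^*c_z .$$
Apply these identities and their $z$-derivatives to $\Psi$, and integrate the squared norms over a ball. Lemma~\ref{lem:bounded} then gives the bounds in (a). The same argument applies to $c(u)$ and $c^*(u)$. Integration over $\R^3$, with and without the weight $U(\eps z)$, controls the kinetic and the external energy. The hard core condition is preserved because $F(x;X)=0$ if $x$ lies in the core of a particle of $X$. This proves (a).

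For (b), write $c(u)-b(u)=(1-\Theta)c(u)+c[\Theta u(1-F)]$. By Lemma~\ref{lem:LY},
\begin{equation}\label{dense}
\norm{\one_{\nu\ge\nu_*/2}\Psi}\ls\nu_*^{-5/6}\norm\Psi_y .
\end{equation}
Using this on both vectors, we see that the first term is $\cO_y(\nu_*^{-5/3})=\cO_y(\eps^{4/3})$. By \eqref{Fbounds}, the matrix element of the second term is $\cO(\eps\sqrt\ell\,\norm{\nu^{1/2}\Phi}\norm{\nu^{1/2}\Psi})$.

For (c), note that $c(v_\ell(\cdot-z)u)$ has norm $\cO(\ell^{-3/2})$ and annihilates every vector without a particle within distance $\ell$ of $z$. Lemma~\ref{lem:LY} therefore gives
\begin{equation}\label{pauli}
\int\norm{c(v_\ell(\cdot-z)u)c_z\Psi}^2\dd z\ls\ell^{-3}\Big\langle\Psi,\sum_k\one_{|x_k-y|\le R+1}\one_{\delta_k\le\ell}\,\Psi\Big\rangle\ls\ell^{-1}\norm\Psi_y^2 .
\end{equation}
Now (c) follows from the Cauchy--Schwarz inequality.

\subsubsection{Proof of (d)}
Let $\Phi$ and $\Psi$ lie in the form domain, with $\Psi$ having one particle more than $\Phi$. Normalise them by $\norm\Phi_y=\norm\Psi_y=1$ and put $\psi(x,X):=(c_x\Psi)(X)$. In this proof, $\delta_k$ refers to the configuration $X$, and $\varphi_k:=\varphi_\ell(x-x_k)$. The symbol $\nabla\varphi_k$ denotes the gradient in $x$. All integrals are over $x$ and $X$, with $|x-y|\le R$.

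We first isolate a class of error terms. Let
$$\Phi_k:=|\nabla_k\Phi|+(1+\delta_k^{-1})|\Phi|,\qquad
\psi_k:=|\nabla_x\psi|+|\nabla_k\psi|+\frac{|\psi|}{|x-x_k|}.$$
By Lemma~\ref{lem:LY}, $\sum_k\norm{\one_{|x_k-y|\le R+1}\Phi_k}^2\ls1$. We also have
\begin{equation}\label{psik}
\sum_k\int\one_{V_k}\one_{|x-x_k|\le\ell}\,\psi_k^2\ls1 .
\end{equation}
For the first term of $\psi_k$, this holds because the cells are disjoint. For the third, it is Lemma~\ref{lem:LY} applied to $\Psi$. For the second, use the antisymmetry of $\Psi$ and the fact that a point of $\R^3$ is the nearest neighbour of at most twelve others. The Cauchy--Schwarz inequality, first in $x$ and then in $(k,X)$, now yields
\begin{equation}\label{negl}
\sum_k\int\one_{V_k}\,m(x-x_k)\,\Phi_k\psi_k\ls\eps\sqrt\ell .
\end{equation}
We call a term \emph{negligible} if it is bounded by a constant times the left side of \eqref{negl}.

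In the commutator, the external fields acting on $X$ and the interactions within $X$ cancel. With $\su=\Theta uF$, there remains
\begin{align*}
\lr{\Phi,[b(u),H]\Psi}={}&\lr{\Phi,b\big((h+\Delta)u\big)\Psi}+\int\overline\Phi\Big(\nabla_x\overline\su\cdot\nabla_x\psi+\sum_kw_\eps(x-x_k)\overline\su\,\psi\Big)\\
&+\sum_k\int\nabla_k\overline\su\cdot\big(\overline\Phi\,\nabla_k\psi-\psi\,\nabla_k\overline\Phi\big).
\end{align*}
Almost everywhere, $\nabla_xF=\sum_k\one_{V_k}\nabla\varphi_k$ and $\nabla_kF=-\one_{V_k}\nabla\varphi_k$. We integrate by parts in the term $F\nabla\overline u\cdot\nabla_x\psi$ and obtain
\begin{align}
\lr{\Phi,([b(u),H]-b(hu))\Psi}={}&\sum_k\int\one_{V_k}\Theta\,\psi\,\nabla\varphi_k\cdot\big(\overline u\,\nabla_k\overline\Phi-\overline\Phi\,\nabla\overline u\big)\label{I}\\
&+\sum_k\int\overline uF\,\nabla_k\Theta\cdot\big(\overline\Phi\,\nabla_k\psi-\psi\,\nabla_k\overline\Phi\big)\label{II}\\
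&+\sum_k\int\Theta\overline\Phi\,\overline u\Big(\one_{V_k}\nabla\varphi_k\cdot(\nabla_x-\nabla_k)\psi+w_\eps(x-x_k)F\psi\Big).\label{III}
\end{align}
The term \eqref{I} is negligible by \eqref{mbounds}.

\medskip\noindent\emph{Estimate of \eqref{II}.}
Since $|\nabla\zeta|^2\ls\zeta$, we have $\sum_k|\nabla_k\Theta|^2\ls\nu_*^{-1}\vartheta$ with $\vartheta:=\one_{\nu_*/2\le\nu\le\nu_*}$. By Lemma~\ref{lem:bounded}a and \eqref{dense},
$$\int_{|z-y|\le R+2}\norm{c[(\vartheta uF)^z]\nabla c_z\Psi}^2\dd z\ls1,\qquad
\norm{c[\vartheta uF]\Psi}+\norm{\vartheta\Phi}\ls\nu_*^{-5/6}.$$
Hence $\eqref{II}=\cO(\nu_*^{-4/3})=\cO(\eps^{16/15})$.

\medskip\noindent\emph{Evaluation of \eqref{III}.}
Let $d_k$ be the distance from $x$ to the particles of $X$ other than $x_k$, and set $\lambda_k:=\chi(|x-x_k|/d_k)$. Then $\lambda_k$ is supported in $V_k$, and
\begin{equation}\label{lambda}
|\nabla_x\lambda_k|+|\nabla_k\lambda_k|\ls\delta_k^{-1},\qquad \lambda_k\ne1\ \Longrightarrow\ \delta_k\le3|x-x_k| .
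\end{equation}
Apply \eqref{weakscat} in the variable $x-x_k$, at fixed $x+x_k$, to $g=\lambda_k\Theta\overline\Phi\,\overline u\psi$. This function vanishes in the hard core, and it lies in $W^{1,1}$ by \eqref{lambda} and Lemma~\ref{lem:LY}. We find
\begin{align}
\eqref{III}={}&\eps\sum_k\int\lambda_k\Theta\,v_\ell(x-x_k)\overline\Phi\,\overline u\psi\label{IIIa}\\
&-\sum_k\int\psi\,\nabla\varphi_k\cdot(\nabla_x-\nabla_k)\big(\lambda_k\Theta\overline\Phi\,\overline u\big)\label{IIIb}\\
&+\sum_k\int(\one_{V_k}-\lambda_k)\Theta\overline\Phi\,\overline u\,\nabla\varphi_k\cdot(\nabla_x-\nabla_k)\psi\label{IIIc}\\
&+\sum_k\int(1-\lambda_k)\Theta\,w_\eps(x-x_k)F\,\overline\Phi\,\overline u\psi .\label{IIId}
\end{align}
By \eqref{mbounds} and \eqref{lambda}, the term \eqref{IIIb} is negligible. So is \eqref{IIIc}, because $|\nabla\varphi_k|\ls m(x-x_k)/\delta_k$ on the support of its integrand.

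In \eqref{IIId}, we have $|x-x_k|\le\eps$, $\delta_k\le3\eps$ and $w_\eps F\ls\eps^{-2}$. At most $\nu_*$ indices $k$ contribute for given $(x,X)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:LY} give
\begin{align*}
|\eqref{IIId}|&\ls\eps^{-2}\Big(\eps^3\sum_k\norm{\one_{|x_k-y|\le R+1}\one_{\delta_k\le3\eps}\Phi}^2\Big)^{1/2}
\Big(\nu_*\int\one_{\operatorname{dist}(x,X)\le\eps}|\psi|^2\Big)^{1/2}\\
&\ls\eps^{-2}\,\eps^{5/2}\,\nu_*^{1/2}\eps=\eps^{11/10}.
\end{align*}

It remains to remove $\lambda_k$ and $\Theta$ from \eqref{IIIa}. If $\delta_k>3\ell$, then $\lambda_k=1$ on the support of $v_\ell(x-x_k)$. The part of \eqref{IIIa} with $\delta_k\le3\ell$ is negligible by \eqref{mbounds}. The same part with $\lambda_k$ replaced by one is, by \eqref{pauli} and Lemma~\ref{lem:LY}, bounded by a constant times
$$\eps\,\ell^{-1/2}\Big(\sum_k\norm{\one_{|x_k-y|\le R+1}\one_{\delta_k\le3\ell}\Phi}^2\Big)^{1/2}\ls\eps\sqrt\ell .$$
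Thus $\eqref{IIIa}=\eps\lr{\Theta\Phi,J_\ell(u)\Psi}+\cO(\eps\sqrt\ell)$. By part (c) and Lemma~\ref{lem:LY}, dropping $\Theta$ costs $\cO(\eps\ell^{-1/2}\nu_*^{-1/3})$. For fixed $\ell$ and small $\eps$, all errors are $\cO(\eps\sqrt\ell)$.\qed

\subsection{Proof of Proposition~\ref{prop:compact}}
For $Q=c^*(u)c(u')\in\fq$, choose $R$ so large that $u$ and $u'$ are supported in $|x|\le R$. Define
$$\tilde Q_y:=b(u_y)^*b(u_y'),\qquad I_\ell(Q):=\ii\big(J_\ell(u)^*c(u')-c^*(u)J_\ell(u')\big).$$
The operator $\tilde Q_y$ and its adjoint are continuous on the form domain. Hence $\eps\frac{\mathrm d}{\mathrm dt}\lr{\Psi_t,\tilde Q_y\Psi_t}=\lr{\Psi_t,\ii[H,\tilde Q_y]\Psi_t}$ in the sense of forms, and likewise for products of such operators.

\begin{lem}\label{lem:Q}
For fixed $\ell$ and small $\eps$, uniformly for $\eps y$ in a compact set,
$$\tilde Q_y=\tau_yQ+\cO_y(\eps),\qquad
\ii[H,\tilde Q_y]=\ii[\dG(h),\tau_yQ]+\eps\,\tau_yI_\ell(Q)+\cO_y(\eps\sqrt\ell).$$
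Moreover, $\tau_yI_\ell(Q)=\cO_y(\ell^{-1/2})$.
\end{lem}
\begin{proof}
The first claim follows from Proposition~\ref{prop:soft}a,b, and the last from Proposition~\ref{prop:soft}a,c. For the second, write
$$[H,\tilde Q_y]=[b(u_y),H]^*b(u_y')-b(u_y)^*[b(u_y'),H]$$
and insert Proposition~\ref{prop:soft}d. In the terms containing $h$, replace each $b$ by $c$ by means of Proposition~\ref{prop:soft}a,b. In the terms containing $J_\ell$, use Proposition~\ref{prop:soft}c and Lemma~\ref{lem:bounded}c, which give an error $\cO_y(\eps^{6/5}\ell^{-1/2})$.
\end{proof}

By density and linearity, it suffices to prove the proposition for symbols $A=\theta\otimes\sigma_Q$ with $\theta\in C_c^\infty(\R^3)$. Take $\ell=1$ and $\tilde\cF:=\int\theta(x)\tilde Q_{x/\eps}\dd x$. On the $N$-particle space,
$$\int|\theta(x)|\,\one_{\nu\ge\nu_*/2}\dd x\ls\eps^3N/\nu_*\to0,$$
where $\nu$ is centred at $y=x/\eps$. With Lemmas~\ref{lem:bounded}a and~\ref{lem:calc}a, this shows that $\norm{\tilde\cF-\cF(A)}\to0$. Lemma~\ref{lem:Q}, Lemma~\ref{lem:calc}d and \eqref{localsum} imply
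\begin{equation}\label{formcomm}
\norm{\cE^{-1/2}[H,\tilde\cF]\cE^{-1/2}}\ls\eps .
\end{equation}
Therefore $\norm{[\cE^{-1},\tilde\cF]}\to0$. Approximating $G_K$ by polynomials in $\cE^{-1}$, we obtain (a).

By (a), replacing every factor $\cF(A)$ in $\lr{\Psi_t,P(\cF)\Psi_t}$ by $G_K\tilde\cF G_K$ causes an error $\cO(K^{-1/2})+o(1)$, uniformly in $t$. By \eqref{formcomm}, the resulting function of $t$ is Lipschitz, uniformly in $\eps$. The Arzel\`a--Ascoli theorem, a diagonal argument and Lemma~\ref{lem:classical} now give (b).\qed

\subsection{Proof of Proposition~\ref{prop:wick}}
Both sides are bounded by a constant times $\prod_i\norm{u_i}_2$, so we may assume $u_i\in C_c^\infty$. Every real test function is a difference of squares of test functions. It thus suffices to test against $\theta^2$ with real $\theta\in C_c^\infty(\R^{1+3})$.

\subsubsection{Approximate invariance under the free evolution}
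In the Hilbert space $\mathcal K$ of Fock space valued functions of $(t,y)$ that are square integrable for the measure $\eps^3\dd t\dd y$, define
$$Z_Q(t,y):=\theta(t,\eps y)\,\tau_y(Q)\Psi_t .$$
Then $\norm{Z_Q}\ls\norm Q$. We denote the scalar product of $\mathcal K$ by $(\cdot,\cdot)$, and functions of $\xi$ act as Fourier multipliers in $y$.

\begin{lem}\label{lem:stat}
For $Q,Q'\in\fq\cup\{1\}$, with $\dot1:=0$,
$$\sup_{z\in\R^3}\big|(Z_{\dot Q},e^{\ii z\cdot\xi}Z_{Q'})+(Z_Q,e^{\ii z\cdot\xi}Z_{\dot Q'})\big|\ls\eps .$$
\end{lem}
\begin{proof}
By linearity, let $Q$ and $Q'$ be monomials. Take $\ell=1$ and $y'=y+z$, with $\eps y$ and $\eps y'$ in the spatial support of $\theta$. Lemmas~\ref{lem:Q} and~\ref{lem:calc}c give $\ii[H,\tilde Q_y]=\tau_y\dot Q+\cO_y(\eps)$. By the Leibniz rule and Proposition~\ref{prop:soft}a,
\begin{align*}
\eps\tfrac{\mathrm d}{\mathrm dt}\lr{\tilde Q_y\Psi_t,\tilde Q'_{y'}\Psi_t}
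={}&\lr{\tau_y(\dot Q)\Psi_t,\tau_{y'}(Q')\Psi_t}+\lr{\tau_y(Q)\Psi_t,\tau_{y'}(\dot Q')\Psi_t}\\
&+\cO(\eps)\big(\norm{\Psi_t}_y^2+\norm{\Psi_t}_{y'}^2\big).
\end{align*}
Integrate against $\eps^3\theta(t,\eps y)\theta(t,\eps y')\dd t\dd y$. The left side gives $\cO(\eps)$ after an integration by parts in $t$, and the error term gives $\cO(\eps)$ by \eqref{localsum}.
\end{proof}

The $C^*$-algebra generated by the $c(u)$ is separable. Along a further subsequence, the limit
$$\omega(O):=\lim_{\eps\to0}\int\theta(t,x)^2\lr{\Psi_t,\tau_{x/\eps}(O)\Psi_t}\dd t\dd x$$
therefore exists for all its elements. It is a translation invariant positive functional. By Lemma~\ref{lem:stat} with $z=0$, the derivatives of its two- and four-point functions along the free evolution vanish for $u_i\in C_c^\infty$. By continuity, they vanish for $u_i\in H^2$. These functions are thus invariant when all $u_i$ are replaced by $e^{\ii t\Delta}u_i$.

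\subsubsection{Invariant states of the free gas}
By Bochner's theorem, $z\mapsto\omega(O\,\tau_zO')$ is the Fourier transform of a finite measure. Hence the limit
$$\omega(O\star O'):=\lim_{\kappa\to0}\int\eta(x)\,\omega(O\,\tau_{x/\kappa}O')\dd x$$
exists. We abbreviate $Q_{ij}:=c^*(u_i)c(u_j)$.

\begin{lem}\label{lem:free}
Let $\omega$ be a translation invariant positive functional whose four-point function is invariant under the free evolution. Then, for all $u_i\in L^2$,
\begin{equation}\label{freewick}
\omega\big(c^*(u_1)c^*(u_2)c(u_3)c(u_4)\big)=\omega(Q_{14}\star Q_{23})-\omega(Q_{13}\star Q_{24}).
\end{equation}
\end{lem}
\begin{proof}
Both sides are $\cO(\prod_i\norm{u_i}_2)$, so we may assume $\hat u_i\in C_c^\infty$. Let $S_i$ be the support of $\hat u_i$.

\emph{Step 1. If one $S_i$ is disjoint from the other three, both sides vanish.}
If $S_i\cap S_j=\emptyset$, then $\int\eta(x)\tau_{x/\kappa}Q_{ij}\dd x=0$ for small $\kappa$, because $\hat\eta$ has compact support. By translation invariance, the average in the definition of $\star$ may be moved to either factor. So the right side vanishes.

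For the left side, antisymmetry and complex conjugation allow us to assume that the isolated support is $S_1$. For $g=(t,y)\in\R^4$, let $\mathsf U_g$ be the Fourier multiplier $e^{\ii(tp^2-y\cdot p)}$, and set
$$O_g:=c^*(\mathsf U_gu_2)c(\mathsf U_gu_3)c(\mathsf U_gu_4).$$
The anticommutator of two odd monomials is a sum of terms each containing one contraction. Therefore
$$\norm{\{O_g^*,O_{g'}\}}\ls k(g'-g),\qquad k(g):=\sum_{i,j\ge2}|\lr{u_i,\mathsf U_gu_j}| .$$
The gradient of the phase of $\mathsf U_g$ is $2tp-y$. For each $g$, its modulus is at least $c|g|$ either on all of $S_1$ or on all of $S_2\cup S_3\cup S_4$, since these sets are compact and disjoint. By non-stationary phase,
\begin{equation}\label{integrable}
\int_{\R^4}|\lr{u_1,\mathsf U_gu_1}|\,k(g)\dd g<\infty .
\end{equation}

Let $\av$ denote the average over $|g|\le T$, where $T\ge1$. For such $g$, we have $\norm{\nabla\mathsf U_gu_1}_2\ls1$ and $\norm{|x|\mathsf U_gu_1}_2\ls T$. Fix $0<\beta<1$. Consider the functions that are constant on the cubes of a grid of mesh $\beta$ and supported in the cubes meeting $|x|\le T/\beta$. They form a space of dimension $L\ls\beta^{-6}T^3$, from which every $\mathsf U_gu_1$ has distance $\cO(\beta)$. Let $(e_j)_{j\ge1}$ be an orthonormal basis of $L^2$ whose first $L$ elements span this space, and put $O^j:=\av\lr{e_j,\mathsf U_gu_1}O_g$. By invariance, the left side of \eqref{freewick} equals
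$$\av\,\omega\big(c^*(\mathsf U_gu_1)O_g\big)=\sum_{j\le L}\omega\big(c^*(e_j)O^j\big)+\cO(\beta).$$
Since $\norm{c(e_j)}=1$, the squared modulus of the sum is at most
\begin{align*}
L\,\omega(1)\sum_{j\ge1}\omega\big(\{O^{j*},O^j\}\big)
&=L\,\omega(1)\av_g\av_{g'}\lr{\mathsf U_gu_1,\mathsf U_{g'}u_1}\,\omega\big(\{O_g^*,O_{g'}\}\big)\\
&\ls\beta^{-6}T^3\,T^{-4}
\end{align*}
by \eqref{integrable}. Let $T\to\infty$ and then $\beta\to0$.

\emph{Step 2. If $S_1\cup S_4$ is disjoint from $S_2\cup S_3$, then \eqref{freewick} holds.}
In this case the left side is $\omega(Q_{14}Q_{23})$ and the last term vanishes. Fix $u_2$ and $u_3$, and let $\Omega:=\R^3\setminus(S_2\cup S_3)$. The form $(\hat u_4,\hat u_1)\mapsto\omega(Q_{14}Q_{23})$ defines a bounded operator on $L^2(\Omega;\C^q)$. By Step~1, its matrix elements between test functions with disjoint supports vanish. It therefore commutes with the characteristic functions of cubes, and hence with all bounded scalar multiplication operators. In particular, $\omega(\tau_y(Q_{14})Q_{23})$ is independent of $y$, so $\omega(Q_{14}Q_{23})=\omega(Q_{14}\star Q_{23})$. By antisymmetry, the same conclusion holds with $3$ and $4$ exchanged.

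\emph{Step 3. The general case.}
Decompose each $\hat u_i$ by a smooth partition of unity of bounded overlap, subordinate to balls of radius $r$. Each piece has norm $\cO(r^{3/2})$. For a quadruple of pieces, join two indices if the supports intersect. If this graph has an isolated vertex, Step~1 applies. If its components are $\{1,4\},\{2,3\}$ or $\{1,3\},\{2,4\}$, Step~2 applies. If they are $\{1,2\},\{3,4\}$, the right side of \eqref{freewick} vanishes. By translation invariance, so does the left side, unless all four supports lie within distance $\cO(r)$ of each other. The latter is also the case if the graph is connected. There are $\cO(r^{-3})$ such quadruples, and each contributes $\cO(r^6)$ to either side. Let $r\to0$.
\end{proof}

\subsubsection{Intermediate scales}
The product $\star$ involves averages over large microscopic distances. To replace them by averages over small macroscopic distances, we show that the frequencies in between carry no weight. For $\eps\le\kappa^2$, let
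$$W_\kappa(\xi):=\chi(|\xi|/\kappa)-\chi(\kappa|\xi|/\eps)\ge0 .$$

\begin{lem}\label{lem:averaging}
For every $Q\in\fq$, \ $\lim\limits_{\kappa\to0}\limsup\limits_{\eps\to0}\,(Z_Q,W_\kappa Z_Q)=0$.
\end{lem}
\begin{proof}
Suppose not. Then there are $Q$ and a sequence $(\kappa,\eps)\to0$ with $\eps\le\kappa^2$ along which $(Z_Q,W_\kappa Z_Q)$ stays away from zero. Taking limits along a free ultrafilter on this sequence, define
$$M(g;Q,Q'):=\lim\big(Z_Q,g(\xi/|\xi|)W_\kappa Z_{Q'}\big),\qquad g\in C(S^2),\quad Q,Q'\in\fq .$$
We will show that $M=0$. Let $\fk:=L^2(\R^3,(1+p^2)^2\dd p;\C^{q\times q})$.

\emph{A trace bound.} We have $W_\kappa\le\chi(|\xi|/2\kappa)^2$. By Lemma~\ref{lem:calc}a,
$$\chi(|\xi|/2\kappa)Z_Q=\theta(t,\eps y)\,\tau_y\big(\cF^{2\kappa}(\eta\otimes\sigma_Q)\big)\Psi_t+\cO(\kappa+\eps/\kappa)\qquad\text{in }\mathcal K .$$
For finitely many $Q_j\in\fq$, the bound \eqref{normP} then gives
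$$\sum_jM(1;Q_j,Q_j)\ls\sup_{n\in\cX}\sum_j|\lr{\eta\otimes\sigma_{Q_j},n}|^2 .$$
The function $\bar n(p):=\int\eta(x)n(x,p)\dd x$ is bounded uniformly in $n\in\cX$. Hence $\lr{\eta\otimes\sigma,n}$ is the scalar product in $\fk$ of $\sigma$ with the vector $(2\pi)^{-3}(1+p^2)^{-2}\bar n$, whose norm is $\cO(1)$. It follows that $M(1;Q,Q)\ls\norm{\sigma_Q}_\fk^2$. By Bessel's inequality, the sum above is $\cO(1)$ whenever the $\sigma_{Q_j}$ are orthonormal, independently of their number.

Consequently, $M(g;Q,Q')=\lr{\sigma_Q,T(g)\sigma_{Q'}}_\fk$, where $T$ is a positive linear map from $C(S^2)$ to the trace class operators on $\fk$. Applying the Radon--Nikodym theorem to its matrix elements, we can write
$$T(g)=\int_{S^2}g(e)\,T_e\,\lambda(\mathrm de)$$
with the finite measure $\lambda=\operatorname{Tr}T$ and trace class operators $T_e\ge0$.

\emph{A commutation relation.} For $g\in C^\infty(S^2)$, let $k(\xi):=g(\xi/|\xi|)W_\kappa(\xi)/|\xi|$. This function is supported in $|\xi|\ge\eps/2\kappa$ and obeys $|\partial^\gamma k|\ls|\xi|^{-1-|\gamma|}$. By a dyadic decomposition, its inverse Fourier transform has $L^1$ norm $\cO(\kappa/\eps)$. Lemma~\ref{lem:stat} therefore implies
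$$(Z_{\dot Q},kZ_{Q'})+(Z_Q,kZ_{\dot Q'})=\cO(\kappa).$$
By Lemma~\ref{lem:calc}b, $Z_{\dot Q}=-2\ii\sum_m\xi_mZ_{P_mQ}+\cO(\eps)$ in $\mathcal K$. Inserting this and passing to the limit, we obtain
$$\int g(e)\Big(\lr{(e\cdot p)\sigma_Q,T_e\sigma_{Q'}}_\fk-\lr{\sigma_Q,T_e(e\cdot p)\sigma_{Q'}}_\fk\Big)\lambda(\mathrm de)=0 .$$
The function $g$ is arbitrary, and a countable set of symbols is dense in $\cS$, which is a core for $e\cdot p$. So $T_e$ commutes with the self-adjoint operator $e\cdot p$ for $\lambda$-almost every $e$. A non-zero eigenvalue of $T_e$ would have a finite-dimensional eigenspace that reduces $e\cdot p$. This is impossible, because $e\cdot p$ has no eigenvectors. Hence $T_e=0$ and $M=0$, a contradiction.
\end{proof}

\subsubsection{Conclusion}
For $Q,Q'\in\fq$, the definitions give
$$\omega(Q^*\star Q')=\lim_{\kappa\to0}\lim_{\eps\to0}\big(Z_Q,\chi(|\xi|/\kappa)Z_{Q'}\big).$$
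By Lemma~\ref{lem:averaging} and the Cauchy--Schwarz inequality, we may replace $\chi(|\xi|/\kappa)$ by $\chi(\kappa|\xi|/\eps)$. The expression under the limits then reads
$$\int\theta(t,x)\theta(t,x')\,\kappa^{-3}\eta\big(\tfrac{x-x'}\kappa\big)\,\lr{\tau_{x/\eps}(Q)\Psi_t,\tau_{x'/\eps}(Q')\Psi_t}\dd t\dd x\dd x'.$$
For fixed $\kappa$, approximate the kernel in $L^1$ by finite sums of products of test functions of $t$, $x$ and $x'$. By Lemma~\ref{lem:calc}a and Proposition~\ref{prop:compact}, the limit $\eps\to0$ replaces the scalar product by
$$\int\overline{n[Q](x)}\;n[Q'](x')\dd\mu_t(n),\qquad n[Q](x):=\frac1{(2\pi)^3}\int\tr\big(\sigma_Q(p)n(x,p)\big)\dd p .$$
The functions $n[Q]$ are uniformly bounded. Letting $\kappa\to0$, we get by dominated convergence
$$\omega(Q^*\star Q')=\int\theta(t,x)^2\int n[Q^*](x)\,n[Q'](x)\dd\mu_t(n)\dd t\dd x .$$
As $n[Q_{ij}](x)=\lr{u_j,n(x)u_i}$, Lemma~\ref{lem:free} yields the claimed limit. It does not depend on the further subsequence used to define $\omega$.\qed

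\subsection{Proof of Proposition~\ref{prop:eq}}
Let first $A=\theta\otimes\sigma_Q$ with $\theta\in C_c^\infty(\R^{1+3})$ and $Q=c^*(u)c(u')$. Put
$$\mathcal LA:=\partial_tA+2p\cdot\nabla_xA-\nabla U\cdot\nabla_pA .$$
We integrate $\frac{\mathrm d}{\mathrm dt}\big(\theta(t,x)\lr{\Psi_t,\tilde Q_{x/\eps}\Psi_t}\big)$ over $(t,x)$. Lemma~\ref{lem:Q}, Lemma~\ref{lem:calc} and \eqref{localsum} give, for fixed $\ell$ and small $\eps$,
\begin{equation}\label{almost}
\int\lr{\Psi_t,\cF(\mathcal LA+\ii[B,A])\Psi_t}\dd t+\int\theta\,\lr{\Psi_t,\tau_{x/\eps}\big(I_\ell(Q)\big)\Psi_t}\dd t\dd x=\cO(\sqrt\ell).
\end{equation}

Let $\gamma$ be a smooth radial probability density supported in the unit ball. For $0<r\le1$, replace each $c_z$ in $J_\ell$ by the smeared operator $\int\gamma(z')c_{z+rz'}\dd z'$, and $c_z^*$ by its adjoint. For every vector $\Phi$,
$$\int_{|z|\le R+1}\Big\lVert\Big(c_z-\int\gamma(z')c_{z+rz'}\dd z'\Big)\Phi\Big\rVert^2\dd z\le r^2\int_{|z|\le R+2}\norm{\nabla c_z\Phi}^2\dd z .$$
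By Proposition~\ref{prop:soft}a and \eqref{localsum}, the replacement changes \eqref{almost} by at most $C_\ell r$. After it, $c^*(u)J_\ell(u')$ is an integral over a compact set of $z$ of normal ordered quartic monomials with square integrable arguments. We apply Proposition~\ref{prop:wick} for each $z$ and integrate. The result is $\lr{u',\Sigma_{\ell,r}(x)n(x)u}$, averaged with respect to $\mu_t$, where $\Sigma_{\ell,r}(x)$ is the Hermitian Fourier multiplier
$$\Sigma_{\ell,r}(x,p)=\int\Big(\hat v_\ell(0)\,\hat\gamma(rk)^2\tr n(x,k)-\hat v_\ell(p-k)\,\hat\gamma(rk)\hat\gamma(rp)\,n(x,k)\Big)\frac{\mathrm dk}{(2\pi)^3}.$$
The term $J_\ell(u)^*c(u')$ is treated by taking the adjoint. Thus the second term in \eqref{almost} converges, up to $C_\ell r$, to
$$\iint\lr{A,-\ii[\Sigma_{\ell,r},n]}\dd\mu_t\dd t .$$
We have $|\Sigma_{\ell,r}(x,p)|\ls\tr\rho_n(x)$, which is integrable uniformly in $n$ by Lemma~\ref{lem:classical}. As $r\to0$ and then $\ell\to0$, $\Sigma_{\ell,r}$ converges almost everywhere to $8\pi a(\tr\rho_n-\rho_n)$. The scalar part commutes with $n$. By dominated convergence, \eqref{almost} becomes
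$$\iint\big(\lr{\mathcal LA,n}+\lr{A,\cC(n)}\big)\dd\mu_t\dd t=0 .$$

For a fixed compact support in $(t,x)$, the left side is continuous with respect to the norm $\sup(1+|p|)^5(|A|+|\nabla_{t,x,p}A|)$. By density, the identity holds for all $A\in C_c^\infty(\R^{1+6};\C^{q\times q})$. Apply it to the function $A_s$ from the proposition, which satisfies $\mathcal LA_s=0$, multiplied by a smooth approximation of $\one_{[0,t]}(s)$. Since $s\mapsto\mu_s$ is weakly continuous, we obtain \eqref{avLS}.\qed

\end{document}
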